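\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Escaping continua for functions with real zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a real transcendental entire function of finite order with only real zeros. We prove that Eremenko's conjecture holds for $f$: every escaping point, however slowly it escapes, lies in an unbounded closed connected set on which the iterates tend to infinity uniformly. Nothing is assumed about singular values or the minimum modulus, so the result covers every transcendental function in the Laguerre--P\'olya class. It also holds for compositions of such functions with each other and with complex polynomials. For positive lower order, the connected set can be taken to be a curve, except possibly at slowly escaping points. We also show that these functions have no Baker domains.
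\end{abstract}
\maketitle

\section{Introduction}

For a transcendental entire function $f$, we write $f^n$ for its $n$th iterate, $F(f)$ for its \textit{Fatou set} and $J(f)$ for its \textit{Julia set}; see \cite{B93} for background. This paper concerns the \textit{escaping set}
\[I(f)=\{z: f^n(z)\to\infty \text{ as } n\to\infty\}.\]
Fatou \cite{Fatou} found curves to $\infty$ in the escaping sets of certain functions and asked how general this phenomenon is. Eremenko \cite{E89} proved that $I(f)$ is never empty, and suggested that all its components are unbounded. This statement is known as \textit{Eremenko's conjecture}. Its \textit{strong form} says that each escaping point can be joined to $\infty$ by a curve in $I(f)$.

The difficulty lies with points that do not escape at the maximal rate. Put $M(r)=M(r,f)=\max_{|z|=r}|f(z)|$ and let $R$ be large. Rippon and Stallard \cite{RS05} proved that the \textit{fast escaping set}
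\[A(f)=\{z:\text{for some } l\geq 0,\ |f^{n+l}(z)|\geq M^n(R) \text{ for all } n\geq 0\}\]
has only unbounded components. However, they also showed \cite{Slow} that there are always points which escape arbitrarily slowly, and Waterman \cite{W} found such points within a prescribed tract, under conditions on the tract. These points are obtained from coverings of annuli, which give no information about the components that contain them. In fact, Mart\'i-Pete, Rempe, and Waterman \cite{MRW} have shown that a component of $I(f)$ can be a single point, so the conjecture is false in general.

The problem is therefore to decide for which functions it is true. The main known results are of two kinds; see the survey \cite{BR}. The first kind concerns the class $\mathcal B$ of functions with a bounded set of singular values. Rottenfusser, R\"uckert, Rempe, and Schleicher \cite{RRRS} proved the strong form for finite compositions of functions of finite order in $\mathcal B$; see also \cite{Bar,Rempe}. The second kind uses the minimum modulus $m(r)$ to show that $I(f)$ is a \textit{spider's web}, that is, a connected set containing loops that surround every bounded set \cite{Fast}.

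Results of the second kind have been developed for functions with real zeros. Recall that $f$ is \textit{real} if $f(\R)\subset\R$. Rippon and Stallard \cite{RS13} proved the conjecture for real functions of order less than $1/2$ with only negative zeros. Nicks, Rippon, and Stallard \cite[Theorem 1.1]{NRS21} proved it for real functions of finite order with only real zeros, provided that
\begin{equation}\label{MinMod}
m^n(r)\to\infty \text{ as } n\to\infty, \text{ for some } r>0.
\end{equation}
They also showed that \eqref{MinMod} always fails for such functions of order greater than $2$. It fails as well for $1/\Gamma(z)$, for $z\sin z$, and for the function $e^{z^2}\cos z$ studied in \cite{W}, none of which is in $\mathcal B$.

Our aim is to settle the conjecture for all real functions of finite order with real zeros. Let $\cR$ denote the class of real transcendental entire functions of finite order with at most finitely many non-real zeros. It contains every transcendental function in the Laguerre--P\'olya class.

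\begin{theorem}\label{Main}
Let $f\in\cR$ or, more generally, let $f$ be a composition of $p\geq1$ functions in $\cR$ and finitely many non-constant polynomials with complex coefficients. Then every component of $I(f)$ is unbounded.

More precisely, there exists $C>0$ such that, for each $\zeta\in I(f)$, there are $n_0\geq0$ and an unbounded closed connected set $X$ containing $\zeta$ with
\begin{equation}\label{Uniform}
|f^n(z)|\geq \frac{|f^n(\zeta)|}{(\log|f^n(\zeta)|)^{C}},\quad\text{for } z\in X \text{ and } n\geq n_0.
\end{equation}
In particular, $f^n\to\infty$ uniformly on $X$.
\end{theorem}

Note that $f$ itself need not be real. For example, \Cref{Main} applies to $ag+b$ whenever $g\in\cR$, $a,b\in\C$ and $a\neq0$. Mart\'i-Pete, Rempe, and Waterman \cite{MRW} ask whether a function of finite order outside $\mathcal B$ can have a bounded component of $I(f)$. \Cref{Main} shows that none of these functions does.

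Our second result shows that, for positive lower order, the strong form can fail only at slowly escaping points.

\begin{theorem}\label{Curves}
Let $f$ be as in \Cref{Main}, and suppose that its $p$ transcendental factors have positive lower order. If $\zeta\in I(f)$ and
\begin{equation}\label{Sum}
\sum_{n=0}^\infty 2^{-pn}\log^+|f^n(\zeta)|=\infty,
\end{equation}
then the set $X$ in \Cref{Main} can be taken to be a curve from $\zeta$ to $\infty$.
\end{theorem}

If \eqref{Sum} fails, then $\log\log|f^n(\zeta)|=O(n)$, so $\zeta$ is \textit{moderately slow escaping} in the sense of \cite{Slow}. In particular, \eqref{Sum} holds throughout $A(f)$, so the escaping sets of all these functions contain curves to $\infty$. We do not know whether \eqref{Sum} can be omitted.

Eremenko and Lyubich \cite{EL92} proved that $I(f)\subset J(f)$ for $f\in\mathcal B$. This is false in $\cR$, but the following substitute holds. Recall that a \textit{Baker domain} is a periodic Fatou component contained in $I(f)$.

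\begin{theorem}\label{Fatou}
Let $f$ be as in \Cref{Main}. Then $f$ has no Baker domains. Under the hypotheses of \Cref{Curves}, the point $\zeta$ does not lie in a simply connected Fatou component.
\end{theorem}

As in \cite{RRRS}, we obtain the set $X$ by pulling back curves along the orbit of $\zeta$. In the class $\mathcal B$ this process is controlled by the expansion estimate of \cite{EL92}. Here there may be critical values of arbitrarily large modulus, so there is no pointwise expansion, and a curve that weaves between the critical values can have a lift that runs a long way towards the origin. We use instead an estimate for the stretching of whole paths, and we find a class of curves, with limited weaving, that is preserved by lifting. The estimate comes from the Levin--Ostrovskii factorization of $f'/f$. It is related to the results on the winding of image curves in \cite{RS13,NRS18}, and the device of reflecting curves into the upper half-plane also appears in \cite{RS13,NRS21}.

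The paper is organized as follows. In Section 2 we define stretching functions and construct escaping continua for their compositions. In Section 3 we show that functions with real zeros are stretching, which proves \Cref{Main}. Section 4 contains the proofs of \Cref{Curves} and \Cref{Fatou}. Section 5 gives examples, including a large family of exponential polynomials to which the method also applies.

\section{Stretching functions and constructing escaping continua}

We call $\log|z|$ the \textit{level} of a point $z\neq0$. A \textit{path} is a continuous map of an interval, and a \textit{subpath} is its restriction to a subinterval. A path is \textit{compact} if its interval is. For a path $\gamma$ in $\C\setminus\{0\}$, choose a continuous branch of $\log\gamma$ and put
\[\|\gamma\|=\diam(\log\gamma),\qquad \ell(\gamma)=\diam(\log|\gamma|),\qquad \omega(\gamma)=\diam(\arg\gamma).\]
We call $\|\gamma\|$ the \textit{size} of $\gamma$. If $\gamma$ is compact, then $N(\gamma)$ denotes the least number of consecutive subpaths of size at most $1$ into which $\gamma$ can be divided. We define $N_\omega(\gamma)$ in the same way, using subpaths with $\omega\leq1$.

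For a transcendental entire function $h$, let
\[B(t)=B_h(t)=\log M(e^t,h)\quad\text{and}\quad \nu(t)=\nu_h(t)=B(t+1)-B(t).\]
Since $B$ is convex and $B(t)/t\to\infty$, the function $\nu$ is non-decreasing and tends to $\infty$, and
\begin{equation}\label{Bnu}
B(t)\leq 2t\nu(t),\quad\text{for large } t.
\end{equation}

\begin{definition}\label{Stretch}
A transcendental entire function $h$ is \textit{stretching} if there exist $c\in(0,1)$ and $R_0>|h(0)|$ such that $c\,\nu(t+1)\leq\nu(t)$ for large $t$, and every compact path $\sigma$ on which $|h|\geq R_0$ has the following properties.
\begin{enumerate}
\item[(S1)] If $\|\sigma\|\geq1$, then $\ell(h\circ\sigma)+N_\omega(h\circ\sigma)\geq c\,\nu(t)$ whenever $t$ is the level of a point of $\sigma$.
\item[(S2)] If $\omega(h\circ\sigma)\leq10$, then $\omega(\sigma)\leq10$.
\item[(S3)] If $\omega(h\circ\sigma)\leq10$ and $\omega(\sigma)\geq1$, then $\ell(h\circ\sigma)\geq c\,\nu(t)$ for the level $t$ of some point of $\sigma$.
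\end{enumerate}
\end{definition}

In this section we prove the following general result.

\begin{theorem}\label{General}
The conclusions of \Cref{Main} hold for every finite composition $f$ of stretching functions.
\end{theorem}

We need two standard facts. The first is path lifting; see \cite[Section II.3]{Rickman}. Let $h$ be a non-constant entire function, let $\gamma:[0,\infty)\to\C$ tend to $\infty$, and let $h(z)=\gamma(0)$. Then $\gamma$ has a \textit{maximal lift} from $z$. This is a path $\sigma:[0,s^*)\to\C$, where $s^*\leq\infty$, such that $\sigma(0)=z$, $h\circ\sigma=\gamma$ on $[0,s^*)$, and $\sigma(s)\to\infty$ as $s\to s^*$. It need not be unique. If $h$ is stretching and $|\gamma|\geq R_0$, then $s^*=\infty$. Indeed, otherwise $\ell+N_\omega$ would be bounded on the subpaths of $\gamma|_{[0,s^*]}$, contrary to (S1).

The second is a form of the two constants theorem.

\begin{lemma}\label{Two}
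For each $\delta>0$ there exists $\theta\in(0,1)$ with the following property. Let $G$ be a bounded convex domain, let $E$ be a compact path in $\overline G$ with $\diam E\geq\delta\diam G$, and let $F$ be holomorphic in $G$ and continuous in $\overline G$. Then
\[|F(z)|\leq\Bigl(\max_E|F|\Bigr)^{\theta}\Bigl(\max_{\overline G}|F|\Bigr)^{1-\theta},\]
for all $z\in G$ with $\dist(z,\partial G)\geq\delta\diam G$.
\end{lemma}

Here $\theta$ is a lower bound for the harmonic measure of $E$ at $z$. To see that there is one, normalize so that $\diam G=1$. The Riemann maps $\mathbb D\to G$ taking $0$ to $z$ are then equicontinuous on $\overline{\mathbb D}$, and the harmonic measure at $0$ of a continuum in $\overline{\mathbb D}$ is at least a constant multiple of its diameter; see \cite[Chapters 2 and 9]{Pom}.

\begin{lemma}\label{High}
There is an absolute constant $K\geq1$ such that, if $h$ is a transcendental entire function and $\sigma$ is a compact path of size at least $1$ through a point of level $t$, then
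\[\max_\sigma\log|h|\geq B(t)-K\nu(t).\]
\end{lemma}

\begin{proof}
There is a subpath of $\sigma$ of diameter at least $e^t/4$ in the disc $D(0,e^{t+1})$. Applying Lemma~\ref{Two} in this disc, at the points of level $t-1$, gives
\[B(t-1)\leq\theta\max_\sigma\log|h|+(1-\theta)B(t+1),\]
with $\theta$ absolute. Since $B(t+1)-B(t-1)\leq2\nu(t)$, we can take $K=2/\theta$.
\end{proof}

In the next three lemmas, $h$ is a stretching function. We shall often use the fact that $|z|$, and hence $\nu(\log|z|)$, is large whenever $|h(z)|$ is large.

\begin{lemma}\label{Pieces}
Let $\sigma$ be a compact path on which $|h|$ is sufficiently large, and let $t$ be the level of its initial point. If $N(\sigma)\geq2$, then
\[N(h\circ\sigma)\geq 2N(\sigma)+\frac c4\,\nu(t).\]
\end{lemma}

\begin{proof}
We may assume that $c\nu\geq20$ at all levels met by $\sigma$. Starting from the initial point, divide $\sigma$ into $q$ subpaths of size exactly $1$ and a remainder of size less than $1$. Then $q\geq N(\sigma)-1\geq1$. Also divide $h\circ\sigma$ into $N(h\circ\sigma)$ subpaths of size at most $1$. Suppose that $m_i$ points of this second division are interior to the $i$th parameter interval of the first. On that interval, $h\circ\sigma$ has $\ell+N_\omega\leq2(m_i+1)$. By (S1), we have $m_1\geq c\nu(t)/2-1$, and $m_i\geq2$ for all $i\leq q$. Hence
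\[N(h\circ\sigma)\geq\sum_{i=1}^q m_i\geq\frac c2\,\nu(t)-1+2(q-1)\geq 2(q+1)+\frac c4\,\nu(t).\qedhere\]
\end{proof}

We now introduce the curves that will be pulled back.

\begin{definition}\label{Tail}
Let $k,b\geq1$. A \textit{$(k,b)$-tail} is a path $\gamma:[0,\infty)\to\C\setminus\{0\}$, tending to $\infty$, such that
\begin{enumerate}
\item[(i)] $\omega(\gamma)\leq10$;
\item[(ii)] $\log|\gamma(s')|\geq\log|\gamma(s)|-b$, for $s\leq s'$;
\item[(iii)] every compact subpath $\gamma'$ satisfies
\[N_\omega(\gamma')\leq k(1+\ell(\gamma'))\quad\text{and}\quad N(\gamma')\leq b(1+\ell(\gamma')).\]
\end{enumerate}
For $|z|\geq e^e$, a \textit{$(k,b)$-route} from $z$ is a compact path $\alpha$ from $z$ with $N(\alpha)\leq2b\log\log|z|$, called the \textit{head}, followed by a $(k,b)$-tail.
\end{definition}

The radial half-line from $z$ to $\infty$ is a route. Moreover, every point $w$ of a $(k,b)$-route from $z$ satisfies
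\begin{equation}\label{RouteBound}
|w|\geq |z|(\log|z|)^{-3b}.
\end{equation}

The following lemma is the main step. It shows that the lift of a tail is again a tail, with the same constants, once a short initial part has been removed.

\begin{lemma}\label{LiftTail}
There exists $k_0=k_0(h)$ and, for each $k\geq k_0$, there exists $b_0=b_0(h,k)$ such that the following holds for $b\geq b_0$ and $R\geq R_1(h,k,b)$. Let $\gamma$ be a $(k,b)$-tail in $\{|w|\geq R\}$ and let $\sigma$ be a lift of $\gamma$ whose initial point has level $t_0$. Then $\sigma$ consists of a compact path $\alpha$ with $N(\alpha)\leq\frac12b\log t_0$, followed by a $(k,b)$-tail.
\end{lemma}

\begin{proof}
Write $t(s)=\log|\sigma(s)|$ and $u(s)=\log|\gamma(s)|$, so that
\begin{equation}\label{Basic}
u(s)-b\leq u(s')\leq B(t(s')),\quad\text{for } s\leq s'.
\end{equation}
Since $R$ is chosen last, we may assume that all levels and all values of $\nu$ that occur below are as large as we wish in terms of $h$, $k$ and $b$. By (S2), we have $\omega(\sigma)\leq10$.

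\smallskip
\textit{Step 1: gains.} The \textit{gain} of a subpath $\sigma'=\sigma|_{[s,s']}$ is $u(s')-u(s)$. By \eqref{Basic}, it is at least $-b$, and it is also at least $\ell(h\circ\sigma')-2b$. Put $c_1=c/(4k)$. From (S1) and property (iii) of $\gamma$, and from (S3), we obtain the following.
\begin{enumerate}
\item[(a)] If $\|\sigma'\|\geq1$, then $\sigma'$ gains at least $c_1\nu(t)$ whenever $t$ is the level of a point of $\sigma'$.
\item[(b)] If $\omega(\sigma')\geq1$, then $\sigma'$ gains at least $\frac12c\,\nu(t)$ for the level $t$ of some point of $\sigma'$.
\end{enumerate}
It is essential that the constant in (b) does not depend on $k$.

\smallskip
\textit{Step 2: counting subpaths.} Divide a compact subpath $\sigma'$ into consecutive pieces with $\omega=1$ and a remainder with $\omega<1$. In each piece, mark a point as in (b). Suppose that $n\geq2$ pieces have their marked points at levels in $[j,j+1)$, where $j$ is an integer. By Lemma~\ref{High}, the first of these pieces contains a point at which
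\[u\geq B(j)-K\nu(j+1)\geq B(j)-\frac Kc\,\nu(j).\]
At the marked point of the last, $u\leq B(j)+\nu(j)$. Between these two points lie two partial pieces, each gaining at least $-b$, and some whole pieces. The whole pieces have positive gain, and $n-2$ of them gain at least $\frac12c\,\nu(j)$. As $\nu(j)\geq2b$, it follows that
\[\tfrac12c\,(n-2)\leq K/c+2.\]
At most $\ell(\sigma')+2$ values of $j$ occur. Hence
\begin{equation}\label{Count1}
N_\omega(\sigma')\leq k_0(1+\ell(\sigma')),
\end{equation}
where $k_0$ depends only on $h$. The same argument, with pieces of size $1$ and with (a) in place of (b), gives
\begin{equation}\label{Count2}
N(\sigma')\leq C_1(1+\ell(\sigma')),
\end{equation}
where $C_1$ depends only on $h$ and $k$.

\smallskip
\textit{Step 3: after an advance there is no long retreat.} Put $a=2+\lceil K/c_1\rceil$. We claim that, if $s_1<s_2\leq s_3$, then
\begin{equation}\label{Advance}
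t(s_2)\geq t(s_1)+a\quad\text{implies that}\quad t(s_3)\geq t(s_2)-a-1.
\end{equation}
Indeed, let $x=t(s_2)-a$. Then $\sigma|_{[s_1,s_2]}$ contains $a$ consecutive subpaths, the $i$th of which runs from level $x+i-1$ to level $x+i$. By Lemma~\ref{High}, the first contains a point at which $u\geq B(x)-K\nu(x)$. By (a), each of the others gains at least $c_1\nu(x)$. Therefore
\[u(s_2)\geq B(x)-K\nu(x)+(a-1)c_1\nu(x)-2b\geq B(x).\]
By \eqref{Basic}, we have $B(t(s_3))\geq B(x)-b\geq B(x-1)$, which proves \eqref{Advance}.

Now let $m$ be the least level on $\sigma$, attained at $s_*$ say, and let $s_*\leq s\leq s'$. If $t(s)<m+a$, then $t(s')\geq m>t(s)-a$. Otherwise \eqref{Advance} applies with $s_1=s_*$. In both cases $t(s')\geq t(s)-a-1$. Together with \eqref{Count1} and \eqref{Count2}, this shows that $\sigma|_{[s_*,\infty)}$ is a $(k,b)$-tail, provided that $k\geq k_0$ and $b\geq\max\{C_1,a+1\}$.

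\smallskip
\textit{Step 4: the initial part.} Let $\alpha=\sigma|_{[0,s_*]}$. By \eqref{Advance}, with $s_1=0$ and $s_3=s_*$, all levels on $\alpha$ lie in $[m,t_0+a+1]$. It remains to estimate $J=\lfloor t_0-m\rfloor$, and we may assume that $J\geq1$. Then $\|\alpha\|\geq1$, and $\alpha$ meets the level $m+j$ for $1\leq j\leq J$. By Lemma~\ref{High} and \eqref{Basic},
\[B(m+j)-K\nu(m+j)\leq\max_{[0,s_*]} u\leq B(m)+b.\]
Thus the numbers $\Phi_j=B(m+j)-B(m)$ satisfy
\[\Phi_j\leq(K+1)\nu(m+j)=(K+1)(\Phi_{j+1}-\Phi_j),\quad\text{for }1\leq j\leq J.\]
With $q=1+1/(K+1)$, this gives
\[q^{J-1}\nu(m)=q^{J-1}\Phi_1\leq\Phi_J\leq(K+1)\nu(t_0).\]
On the other hand, $u(0)>0$, so (a) and \eqref{Bnu} give
\[c_1\nu(t_0)\leq u(s_*)-u(0)\leq B(m)\leq2t_0\nu(m).\]
Hence $q^{J-1}\leq2(K+1)t_0/c_1$. Since $\ell(\alpha)\leq J+a+2$, we deduce from \eqref{Count2} that $N(\alpha)\leq C_2\log t_0$, where $C_2$ depends only on $h$ and $k$. The lemma follows with $b_0=\max\{C_1,a+1,2C_2\}$.
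\end{proof}

Each lifting adds a new initial part to a curve. Lemma~\ref{Pieces} shortens the earlier parts quickly enough to compensate for this.

\begin{lemma}\label{LiftRoute}
Let $k\geq k_0(h)$ and $b\geq b_0(h,k)$. If $|h(z)|$ is sufficiently large, then every $(k,b)$-route from $h(z)$ has a lift which is a $(k,b)$-route from $z$.
\end{lemma}

\begin{proof}
By \eqref{RouteBound}, the whole route lies as far from the origin as we wish. Take a lift from $z$, let $\alpha_1$ be the part lying over the head, and put $t=\log|z|$. By \eqref{Bnu},
\[N(h\circ\alpha_1)\leq2b\log B(t)\leq2b\log t+2b\log(2\nu(t))\leq 2b\log t+\frac c4\,\nu(t).\]
So $N(\alpha_1)\leq b\log t$, by Lemma~\ref{Pieces}. In particular, $\alpha_1$ ends at a level $t_0\leq t+b\log t\leq t^2$. By Lemma~\ref{LiftTail}, the rest of the lift is a compact path $\alpha_2$ with $N(\alpha_2)\leq b\log t$, followed by a $(k,b)$-tail. We take $\alpha_1$ followed by $\alpha_2$ as the new head.
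\end{proof}

\begin{proof}[Proof of \Cref{General}]
Let $f=h_p\circ\dots\circ h_1$, where each $h_j$ is stretching. Extend the sequence $(h_j)$ periodically and put $H_j=h_j\circ\dots\circ h_1$, with $H_0$ the identity. Choose $k$, and then $b$, so that Lemma~\ref{LiftRoute} applies to each $h_j$.

Given $\zeta\in I(f)$, put $z_j=H_j(f^{n_0}(\zeta))$. As entire functions are bounded on bounded sets, we can make all the $|z_j|$ as large as we wish by taking $n_0$ large. For each $n$, start with the radial half-line from $z_n$ and apply Lemma~\ref{LiftRoute} $n$ times. This gives a path $\sigma_n$ such that
\begin{equation}\label{Routes}
H_j\circ\sigma_n \text{ is a $(k,b)$-route from } z_j,\quad\text{for } 0\leq j\leq n.
\end{equation}

Let $\tau_n$ be a maximal lift of $\sigma_n$ under $f^{n_0}$ from $\zeta$. For $r>|\zeta|$, stop each $\tau_n$ when it first meets $\{|z|=r\}$. A subsequence of these paths converges in the Hausdorff metric to a continuum $X_r$ joining $\zeta$ to this circle. By \eqref{RouteBound}, \eqref{Routes} and continuity, \eqref{Uniform} holds on $X_r$ with $C=3b$. We take $X$ to be the closure of $\bigcup_rX_r$.
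\end{proof}

\section{Stretching for functions with real zeros}

In this section we prove \Cref{Main}. Fix $g\in\cR$, put $L=g'/g$, and let $\HH$ be the upper half-plane. Here $c$ and $C$ denote positive constants, not always the same, that depend only on the functions involved. Our starting point is the factorization of Levin and Ostrovskii \cite{LO}; see also \cite{BEL}.

\begin{lemma}\label{Factor}
We have $L=\phi\psi$, where $\phi$ is rational and either $\psi\equiv1$ or $\psi$ is a real meromorphic function with $\psi(\HH)\subset\HH$.
\end{lemma}

We recall the reason. If $g$ has finitely many zeros, then $L$ is rational. Otherwise, list the distinct real zeros $a_j$ in increasing order, choose zeros $b_j\in(a_j,a_{j+1})$ of $g'$, and let $\psi$ be the product of $(1-z/b_j)/(1-z/a_j)$ over all $j$ with $a_ja_{j+1}>0$. For $z\in\HH$, the argument of $\psi(z)$ is the total angle subtended at $z$ by the intervals $(a_j,b_j)$, so $\psi(z)\in\HH$. The function $\phi=L/\psi$ has finitely many poles. Its proximity function is $O(\log r)$, by the lemma on the logarithmic derivative and the Schwarz--Pick lemma, so $\phi$ is rational.

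The Schwarz--Pick lemma also shows that $\log|\psi(z)/\psi(z')|$ is at most the hyperbolic distance between $z$ and $z'$ in $\HH$ (with curvature $-1$). Hence, for large $r$,
\begin{equation}\label{Harnack}
|L(z)|\leq C\Bigl(1+\frac{|z-z'|^2}{\im z\,\im z'}\Bigr)|L(z')|,
\end{equation}
whenever $z,z'\in\HH$ have moduli in $[r/4,4r]$. We first use this to identify $\nu_g$.

\begin{lemma}\label{Degree}
For large $r$, we have $c\,r|L(ir)|\leq\nu_g(\log r)\leq C\,r|L(ir)|$. Consequently, $\nu_g(t+1)\leq C\nu_g(t)$ for large $t$.
\end{lemma}

\begin{proof}
Put $u=\log|g|$, and let $z\in\HH$ with $r/4\leq|z|\leq4r$. Integrating \eqref{Harnack}, with $z'=ir$, from $ir$ to $i|z|$ and then along a circle to $z$, we obtain
\[|u(z)-u(ir)|\leq C\,r|L(ir)|\Bigl(1+\log\frac{|z|}{|\im z|}\Bigr).\]
By symmetry this also holds in the lower half-plane. The submean value inequality, on discs of radius $r$ with centres on $\{|z|=er\}$, now gives $\log M(er,g)\leq u(ir)+Cr|L(ir)|$. This proves the upper bound.

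Next, $v=\log M(er,g)-u$ is non-negative and superharmonic in $D(0,er)$, and $v(z_0)=\nu_g(\log r)$ for some $z_0\in\overline\HH$ with $|z_0|=r$. Put $z_1=z_0+ir/2$. Then $v$ is harmonic in $D(z_1,r/4)\subset D(z_0,r)$, and comparing means over these discs gives $v(z_1)\leq16v(z_0)$. Hence
\[|L(z_1)|=|\nabla v(z_1)|\leq C\nu_g(\log r)/r.\]
The lower bound and the last statement now follow from \eqref{Harnack}.
\end{proof}

For a path $\tau$, let $\tau^+=\re\tau+i|\im\tau|$ be its \textit{fold} into $\overline\HH$. The next lemma takes the place of the expansion estimate in the class $\mathcal B$. Note that the path is allowed to pass through critical points.

\begin{lemma}\label{Fold}
Let $\tau$ be a compact path which avoids $0$ and the zeros of $g$, and let $z$ be a point of $\tau$ with $|z|$ sufficiently large. Then
\[\|g\circ\tau^+\|\geq c\,\min\{1,\|\tau\|\}^2\,\nu_g(\log|z|).\]
\end{lemma}

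\begin{proof}
By symmetry we may assume that $z\in\overline\HH$. Put $r=|z|$, $\delta=\min\{1,\|\tau\|\}$ and $d=\delta r/16$; we may assume that $\delta>0$. The diameter of $\tau$ is at least $\delta r/4$. Folding preserves distances from real points, so it reduces the diameter of a path by at most a factor of $2$. Hence $\tau^+$ has a subpath $E$ in $\overline D(z,d)$ that joins $z$ to $\partial D(z,d)$.

Put $z'=z+2id$ and $\Lambda=d|L(z')|$. By \eqref{Harnack} and Lemma~\ref{Degree},
\begin{equation}\label{Lambda}
\Lambda\geq c\,\frac{d^2}{r}|L(ir)|\geq c\,\delta^2\nu_g(\log r).
\end{equation}
Let $y=(\im z)/d$ and define
\[F(\xi)=\frac1\Lambda\log\frac{g(z+d\xi)}{g(z')},\quad\text{for } |\xi|<4,\ \im\xi>-y,\]
with $F(2i)=0$. Then $|F'(2i)|=1$. By \eqref{Harnack}, we have $|F'(\xi)|\leq C(1+1/(y+\im\xi))$, and so
\[|F(\xi)|\leq C\Bigl(1+\log^+\frac1{y+\im\xi}\Bigr).\]
Now $\re F$ extends to a subharmonic function in $D(0,4)$, symmetric in the line $\im\xi=-y$. The last estimate bounds its $L^1$ norm independently of $y$. Therefore $\re F\leq C$ on $\overline D(0,3)$.

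It follows that $e^F$ is bounded by a constant on the convex domain $G=D(0,3)\cap\{\im\xi>-y\}$, and it extends continuously to $\overline G$. Put $\varepsilon=\|g\circ\tau^+\|/\Lambda$. On the path $(E-z)/d$, which has diameter at least $1$, we have $|e^F-e^{F(0)}|\leq C\varepsilon$. By Lemma~\ref{Two},
\[|e^F-e^{F(0)}|\leq C\varepsilon^\theta\quad\text{on } \overline D(2i,1/2),\]
where $\theta$ is absolute. Cauchy's estimate at $2i$ gives $1\leq C\varepsilon^\theta$. So $\varepsilon\geq c$, and the result follows from \eqref{Lambda}.
\end{proof}

To compare $g\circ\tau^+$ with $g\circ\tau$, note that at each parameter their values are equal or conjugate. Thus $\ell(g\circ\tau^+)=\ell(g\circ\tau)$. Also,
\begin{equation}\label{Unfold}
\omega(g\circ\tau^+)\leq2\omega(g\circ\tau),\quad\text{if }\omega(g\circ\tau)\leq2,
\end{equation}
since $g\circ\tau^+$ then lies in the union of a sector of opening $\omega(g\circ\tau)$ and its mirror image, whose total opening is less than $2\pi$.

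Next, we show that lifts cannot spiral.

\begin{lemma}\label{Spiral}
Let $\tau$ be a compact path, sufficiently far from the origin, which avoids the zeros of $g$. If $\omega(g\circ\tau)\leq11$, then $\omega(\tau)\leq2\pi+1$.
\end{lemma}

\begin{proof}
Suppose that $\tau$ lies in $\{|z|>R\}$ and that $\omega(\tau)>2\pi+1$. Then $\tau$ has a subpath $\tau'$ which joins the positive and negative real axes within the closed upper or lower half-plane. Together with its mirror image, $\tau'$ forms a closed curve. When suitably oriented, this curve has index $1$ about each point of $D(0,R)$, and index $0$ or $1$ about each real zero of $g$. For large $R$, all the non-real zeros lie in $D(0,R)$. By symmetry and the argument principle, $\omega(g\circ\tau')$ is then at least $\pi$ times the number of zeros in $D(0,R)$. If $g$ has infinitely many zeros, this is a contradiction for large $R$.

Otherwise $g=Pe^Q$, where $P$ and $Q$ are polynomials and $Q$ is not constant. Take a narrow sector about a ray on which the leading term of $Q$ is positive. Far out in this sector there is a branch of $\arg g$, which tends to $+\infty$ along one side and to $-\infty$ along the other. Since $\tau$ crosses the sector from side to side, we again have a contradiction for large $R$.
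\end{proof}

We now combine these estimates. The last part of the next lemma will be used in Section 4.

\begin{lemma}\label{RealStretch}
Let $h=P\circ g\circ Q$, where $g\in\cR$ and $P,Q$ are non-constant polynomials. Then $h$ is stretching. Moreover, if $\sigma$ is a compact path on which $|h|$ is sufficiently large and $\|h\circ\sigma\|\leq1$, then
\begin{equation}\label{Root}
\|\sigma\|^2\leq\frac{C\,\|h\circ\sigma\|}{\nu_h(\log|z|)},\quad\text{for each point } z \text{ of }\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Near $\infty$, the function $\log P(w)-(\deg P)\log w$ is holomorphic and bounded. So, for all paths $\gamma$ sufficiently far from the origin,
\begin{equation}\label{Poly}
\|\gamma\|\leq2\|P\circ\gamma\|,\quad \ell(\gamma)\leq\ell(P\circ\gamma)+\tfrac12,\quad \omega(\gamma)\leq\omega(P\circ\gamma)+\tfrac12,
\end{equation}
and similarly for $Q$. Also, for some $\beta\in\R$,
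\[B_h(t)=(\deg P)\,B_g\bigl((\deg Q)t+\beta+o(1)\bigr)+O(1).\]
By convexity and Lemma~\ref{Degree}, it follows that $\nu_h(\log|z|)$ is comparable to $\nu_g(\log|Q(z)|)$ for large $|z|$, and that $\nu_h(t+1)\leq C\nu_h(t)$ for large $t$.

Let $\sigma$ be a compact path on which $|h|$ is large, and put $\tau=Q\circ\sigma$. Then $\sigma$, $\tau$ and $g\circ\tau$ are all far from the origin.

For (S1), suppose that $\|\sigma\|\geq1$, so that $\|\tau\|\geq1/2$. On a parameter interval where $\omega(h\circ\sigma)\leq1$, we have $\omega(g\circ\tau^+)\leq3$, by \eqref{Unfold} and \eqref{Poly}. Therefore
\[\|g\circ\tau^+\|\leq\ell(h\circ\sigma)+\tfrac12+3N_\omega(h\circ\sigma),\]
and (S1) follows from Lemma~\ref{Fold}.

Next, suppose that $\omega(h\circ\sigma)\leq10$. By \eqref{Poly} and Lemma~\ref{Spiral}, we have $\omega(\sigma)\leq2\pi+3/2<10$, which is (S2). If also $\omega(\sigma)\geq1$, then $\omega(\tau)\geq1/2$. So $\tau$ has a subpath $\tau'$, in the closed upper or lower half-plane, with $\omega(\tau')\geq1/4$. For this subpath,
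\[\|g\circ(\tau')^+\|=\|g\circ\tau'\|\leq\ell(h\circ\sigma)+11.\]
Since $\nu_h\to\infty$, (S3) follows from Lemma~\ref{Fold} applied to $\tau'$.

Finally, suppose that $\|h\circ\sigma\|\leq1$. Then $\|g\circ\tau^+\|\leq3\|g\circ\tau\|\leq6\|h\circ\sigma\|$, by \eqref{Unfold} and \eqref{Poly}. Lemma~\ref{Fold} shows first that $\|\tau\|<1$ and then, since $\|\sigma\|\leq2\|\tau\|$, that \eqref{Root} holds.
\end{proof}

\begin{proof}[Proof of \Cref{Main}]
We can write $f=h_p\circ\dots\circ h_1$, where each $h_j$ has the form in Lemma~\ref{RealStretch}. Each $h_j$ is therefore stretching, and \Cref{General} applies.
\end{proof}

\section{Curves and Fatou components in the escaping set}

In this section, $f=h_p\circ\dots\circ h_1$ is as in the proof of \Cref{Main}. We keep the notation $H_j$, $z_j$ and $\sigma_n$ from the proof of \Cref{General}. We first show that condition \eqref{Sum} forces pullbacks to shrink, even if the orbit passes near a critical point at every step.

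\begin{lemma}\label{Shrink}
Let $f$ and $\zeta$ be as in \Cref{Curves}, and let $n_0$ be sufficiently large. Then there is a sequence $\varepsilon_j\to0$ with the following property. Let $\sigma$ be a compact path such that $\|H_j\circ\sigma\|\leq1$ and, for $0\leq i\leq j$, the path $H_i\circ\sigma$ contains a point of modulus at least $|z_i|^{1/2}$. Then $\|\sigma\|\leq\varepsilon_j$.
\end{lemma}

\begin{proof}
Each $h_i$ has positive lower order. So, by \eqref{Bnu}, there exists $\kappa>0$ such that $\nu_{h_i}(t)\geq Ce^{2\kappa t}$ for all $i$ and all large $t$, where $C$ is the constant in \eqref{Root}. Suppose that $i<j$ and $\|H_{i+1}\circ\sigma\|\leq1$. Then $|h_{i+1}|\geq|z_{i+1}|^{1/2}/e$ on $H_i\circ\sigma$, so \eqref{Root} gives
\[\|H_i\circ\sigma\|^2\leq|z_i|^{-\kappa}\|H_{i+1}\circ\sigma\|\leq1.\]
By downward induction on $i$,
\[\|\sigma\|\leq\varepsilon_j:=\exp\Bigl(-\kappa\sum_{i=0}^{j-1}2^{-i-1}\log|z_i|\Bigr).\]
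Since $z_{pn}=f^{n_0+n}(\zeta)$, it follows from \eqref{Sum} that $\varepsilon_j\to0$.
\end{proof}

\begin{proof}[Proof of \Cref{Curves}]
Regard the paths $\sigma_n$ in \eqref{Routes} as compact paths from $z_0$ to $\infty$ in the Riemann sphere. We claim that, for each $m\geq1$, there exists $N_m$ such that every $\sigma_n$ can be divided into at most $N_m$ subpaths of spherical diameter at most $1/m$.

Choose $r$ so large that $\{|z|\geq r\}$ has spherical diameter at most $1/m$ and the heads of all the $\sigma_n$ lie in $D(0,r)$. Let $\sigma_n'$ be the part of $\sigma_n$ up to its last point on $\{|z|=r\}$. By Definition~\ref{Tail}(ii), it lies in $\{|z|\leq e^br\}$. Choose $j$ so that paths of size at most $\varepsilon_j$ have spherical diameter at most $1/m$.

For $n\geq j$, the path $H_j\circ\sigma_n'$ is an initial part of a route from $z_j$, and it lies in a disc that is independent of $n$. By Definition~\ref{Tail} and \eqref{RouteBound}, the numbers $N(H_j\circ\sigma'_n)$ are bounded. If $n_0$ is large, then \eqref{RouteBound} and \eqref{Routes} show that Lemma~\ref{Shrink} applies to each of the corresponding subpaths of $\sigma_n'$. This proves the claim for $n\geq j$, and the remaining values of $n$ are covered by increasing $N_m$.

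We now use a standard compactness argument; compare \cite{AB}. Parametrize each $\sigma_n$ by $[0,1]$ in such a way that, for every $m$, each subpath of the $m$th division has a parameter interval of length at least $2^{-m}/N_m$. This is possible because $\sum_{m\geq1}2^{-m}=1$. The paths $\sigma_n$ are then equicontinuous, so a subsequence converges uniformly to a path from $z_0$ to $\infty$. Stop this path when it first reaches $\infty$, and let $X$ be a maximal lift of it under $f^{n_0}$ from $\zeta$. Then $X$ is a curve from $\zeta$ to $\infty$, and it satisfies \eqref{Uniform}, by \eqref{RouteBound} and \eqref{Routes}.
\end{proof}

\begin{proof}[Proof of \Cref{Fatou}]
We use Baker's results \cite{Baker75,Baker84} that multiply connected Fatou components are wandering and that, if there is one, then all Fatou components are bounded. In that case $f$ maps each component properly onto another. So, in every case, the image of a simply connected Fatou component lies in a simply connected Fatou component.

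Let $U\subset I(f)$ be a simply connected Fatou component, and let $\sigma$ be a compact path in $U$ of finite hyperbolic length $\lambda$. Fix $a\in J(f)$. By Koebe's theorem, the hyperbolic density of the component containing $f^n(U)$ is at least $1/(2|z-a|)$. Since $f^n\to\infty$ uniformly on $\sigma$, the Schwarz--Pick lemma gives
\begin{equation}\label{Length}
\int_{f^n\circ\sigma}\frac{|dz|}{|z|}\leq4\lambda,\quad\text{for large } n.
\end{equation}

Suppose first that $U$ is a Baker domain, of period $q$. Let $\gamma$ be a smooth path in $U$ from a point $z$ to $f^q(z)$. The paths $f^{qn}\circ\gamma$, $n\geq n_1$, join up to form a path $\Gamma$ to $\infty$ in $U$. If $n_1$ is large, then all the paths $H_j\circ\Gamma$ are as far from the origin as we wish. Take a compact subpath $\sigma$ of $\Gamma$ with $N(\sigma)\geq2$. By Lemma~\ref{Pieces}, we have $N(H_j\circ\sigma)\geq2^j$ for all $j$. This contradicts \eqref{Length}.

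Now suppose that the hypotheses of \Cref{Curves} hold and that $\zeta$ lies in a simply connected Fatou component. Then so does $z_0$. Let $\sigma$ be a non-degenerate segment through $z_0$ in this component, with $\lambda\leq1/4$. By \eqref{Length}, we have $\|H_{pn}\circ\sigma\|\leq1$ for large $n$. Lemma~\ref{Shrink} now gives $\|\sigma\|=0$, which is a contradiction.
\end{proof}

\section{Examples}

We begin with functions for which neither the results on the class $\mathcal B$ nor the minimum modulus condition \eqref{MinMod} is available.

\begin{example}
The function $f(z)=e^{z^2}\cos z$ belongs to $\cR$ and has lower order $2$. Its critical values are unbounded, and it tends to $0$ along the imaginary axis. Waterman \cite[Section 5]{W} showed that each of its two tracts contains orbits that escape arbitrarily slowly. By \Cref{Main}, each point $\zeta$ of such an orbit lies in an unbounded closed connected set $X$ on which the iterates tend to $\infty$ uniformly. For large $n$, the set $f^n(X)$ lies in the same tract as $f^n(\zeta)$, since it is connected and $|f|>1$ on it.

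Similarly, all three of our theorems apply to
\[\frac a{\Gamma(z)}+b\quad\text{and}\quad az\sin z+b,\quad\text{for } a,b\in\C,\ a\neq0.\]
The function $1/\Gamma$ maps $[0,\infty)$ into a bounded subset of itself, so its escaping set is not a spider's web. Thus the spider's web conclusion of \cite[Theorem 1.1]{NRS21} can fail without \eqref{MinMod}, although Eremenko's conjecture remains true.
\end{example}

Next, we show that none of the three conditions defining $\cR$ can be dropped from \Cref{Fatou}.

\begin{example}
Fatou's function $z+1+e^{-z}$ is real and of finite order, and it has a Baker domain \cite{Fatou}. The function $2z(1+e^{iz})$ has finite order and only real zeros, while $2z\exp(e^{-z})$ is real and has only real zeros. These last two functions are $2z+o(1)$ as $z\to\infty$ in a sector, so they too have Baker domains.

Condition \eqref{Sum} is also needed in \Cref{Fatou}. Indeed, the function $z\cos z+2\pi$ has simply connected wandering domains in which the iterates tend to $\infty$ at a linear rate \cite{AD}.
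\end{example}

Finally, we use \Cref{General} to prove Eremenko's conjecture for a family whose zeros need not lie near a line.

\begin{example}
Let
\[h=P_1e^{Q_1}+\dots+P_me^{Q_m},\]
where the $P_i$ are non-zero polynomials and the $Q_i$ are polynomials of the same degree $d\geq1$, with leading coefficients $\lambda_i$. Suppose that $\lambda_i/\lambda_j\notin\R$ for $i\neq j$. Then $h$ is stretching, and so the conclusions of \Cref{Main} hold for $h$.

To prove this, put $V(z)=\max_i\re(\lambda_iz^d)$, and let $S$ be the finite union of rays on which this maximum is attained more than once. As $r\to\infty$,
\begin{equation}\label{Limit}
r^{-d}\log|h(rz)|\leq V(z)+o(1)
\end{equation}
locally uniformly in $\C$. Off $S$ a single term of $h$ dominates, so equality holds in \eqref{Limit} locally uniformly in $\C\setminus(S\cup\{0\})$. In particular, $\nu_h(t)$ is comparable to $e^{dt}$. If $|\lambda_i|$ is maximal, then the $i$th term dominates in a sector about a ray on which $\lambda_iz^d>0$. So (S2) follows as in the last part of the proof of Lemma~\ref{Spiral}.

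Since $\omega\leq N_\omega$, both (S1) and (S3) will follow if we show that $\|h\circ\sigma\|\geq cr^d$ whenever $\sigma$ avoids the zeros of $h$, has size at least $1$, and contains a point of large modulus $r$. Suppose that this is false. Passing to subpaths and to a subsequence, we find $r_n\to\infty$ and paths $\gamma_n$ with the following properties: $\|h\circ\gamma_n\|=o(r_n^d)$; the sets $\gamma_n/r_n$ converge to a non-degenerate continuum $E\subset\C\setminus\{0\}$; and $r_n^{-d}\log|h|$ tends uniformly on $\gamma_n$ to some $\mu\in[-\infty,\infty)$.

Near any point of $E\setminus S$, a branch of $r_n^{-d}\log h(r_nz)$ would converge to some $\lambda_iz^d$. This function would then be constant on a non-degenerate continuum, which is impossible. So $E$ is a segment of a ray of $S$.

Let $x\in E$. By \eqref{Limit}, we have $\mu\leq V(x)$. For small $\varepsilon>0$, apply Lemma~\ref{Two} to $h(r_nz)$ in $D(x,\varepsilon)$, at a point of $D(x,\varepsilon/2)\setminus S$, and let $n\to\infty$. This gives
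\[V(x)\leq\theta\mu+(1-\theta)V(x)+O(\varepsilon),\]
with $\theta$ absolute, and so $\mu=V(x)$. Thus $V$ is constant on $E$ and, by homogeneity, it vanishes there. So two of the numbers $\lambda_ix^d$ are purely imaginary, contrary to our hypothesis.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \textit{Duke Math. J.}, 99:419--453, 1999.

\bibitem{AD} W. Assheton Don. Wandering cauliflowers. Preprint.

\bibitem{Baker75} I. N. Baker. The domains of normality of an entire function. \textit{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 1:277--283, 1975.

\bibitem{Baker84} I. N. Baker. Wandering domains in the iteration of entire functions. \textit{Proc. London Math. Soc.}, 49:563--576, 1984.

\bibitem{Bar} K. Bara\'nski. Trees and hairs for some hyperbolic entire maps of finite order. \textit{Math. Z.}, 257:33--59, 2007.

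\bibitem{B93} W. Bergweiler. Iteration of meromorphic functions. \textit{Bull. Amer. Math. Soc.}, 29:151--188, 1993.

\bibitem{BEL} W. Bergweiler, A. Eremenko, and J. K. Langley. Real entire functions of infinite order and a conjecture of Wiman. \textit{Geom. Funct. Anal.}, 13:975--991, 2003.

\bibitem{BR} W. Bergweiler and L. Rempe. The escaping set in transcendental dynamics. arXiv:2507.11370, 2025.

\bibitem{E89} A. E. Eremenko. On the iteration of entire functions. In \textit{Dynamical systems and ergodic theory}, Banach Center Publ. 23, pages 339--345. PWN, Warsaw, 1989.

\bibitem{EL92} A. E. Eremenko and M. Yu. Lyubich. Dynamical properties of some classes of entire functions. \textit{Ann. Inst. Fourier}, 42:989--1020, 1992.

\bibitem{Fatou} P. Fatou. Sur l'it\'eration des fonctions transcendantes enti\`eres. \textit{Acta Math.}, 47:337--370, 1926.

\bibitem{LO} B. Ja. Levin and I. V. Ostrovskii. The dependence of the growth of an entire function on the distribution of the zeros of its derivatives. \textit{Sibirsk. Mat. Zh.}, 1:427--455, 1960.

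\bibitem{MRW} D. Mart\'i-Pete, L. Rempe, and J. Waterman. Eremenko's conjecture, wandering Lakes of Wada, and maverick points. \textit{J. Amer. Math. Soc.}, 38, 2025. arXiv:2108.10256.

\bibitem{NRS18} D. A. Nicks, P. J. Rippon, and G. M. Stallard. Baker's conjecture for functions with real zeros. \textit{Proc. London Math. Soc.}, 117:100--124, 2018.

\bibitem{NRS21} D. A. Nicks, P. J. Rippon, and G. M. Stallard. Eremenko's conjecture for functions with real zeros: the role of the minimum modulus. \textit{Int. Math. Res. Not.}, 2021. arXiv:1810.07814.

\bibitem{Pom} Ch. Pommerenke. \textit{Boundary behaviour of conformal maps}. Springer, Berlin, 1992.

\bibitem{Rempe} L. Rempe. On a question of Eremenko concerning escaping components of entire functions. \textit{Bull. London Math. Soc.}, 39:661--666, 2007.

\bibitem{Rickman} S. Rickman. \textit{Quasiregular mappings}. Springer, Berlin, 1993.

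\bibitem{RS05} P. J. Rippon and G. M. Stallard. On questions of Fatou and Eremenko. \textit{Proc. Amer. Math. Soc.}, 133:1119--1126, 2005.

\bibitem{Slow} P. J. Rippon and G. M. Stallard. Slow escaping points of meromorphic functions. \textit{Trans. Amer. Math. Soc.}, 363:4171--4201, 2011.

\bibitem{Fast} P. J. Rippon and G. M. Stallard. Fast escaping points of entire functions. \textit{Proc. London Math. Soc.}, 105:787--820, 2012.

\bibitem{RS13} P. J. Rippon and G. M. Stallard. Baker's conjecture and Eremenko's conjecture for functions with negative zeros. \textit{J. Anal. Math.}, 120:291--309, 2013.

\bibitem{RRRS} G. Rottenfusser, J. R\"uckert, L. Rempe, and D. Schleicher. Dynamic rays of bounded-type entire functions. \textit{Ann. of Math.}, 173:77--125, 2011.

\bibitem{W} J. Waterman. Slow escape in tracts. arXiv:1809.01068, 2018.

\end{thebibliography}
\end{document}
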